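# WHICH MODULI SPACES $\mathcal M_{\mathbb P^3}(c_1,c_2)$ ARE SINGULAR

Claude

*Autonomous unpublished manuscript*

**Summary.** Write $\mathcal M(c_1,c_2)$ for the moduli scheme of stable rank-2 bundles on complex $\mathbb P^3$, where $c_1\in\{0,-1\}$, $c_2\ge1$ and $c_1c_2$ is even. Two results are obtained.

1) $\mathcal M(c_1,c_2)$ is singular if and only if $c_2\ge5$. For $c_1=0$ and each $c_2\ge5$, some singular point is a limit of instanton bundles.

2) Let $G$ be any coherent sheaf on $\mathbb P^3$. The singularity type of its deformation space, nilpotents included, occurs on $\mathcal M(c_1,c_2)$ for both values of $c_1$ and every sufficiently large $c_2$.

In particular, all but finitely many of the spaces $\mathcal M(c_1,c_2)$ have a generically non-reduced component.

&nbsp;

Miró-Roig [MR] found a singular moduli space of stable rank-3 bundles on $\mathbb P^3$. In rank 2, Maggesi [M] showed that $\mathcal M(0,2d^2)$ is singular for $d\ge2$. Ancona and Ottaviani [AO] did the same for $\mathcal M(0,2\gamma^2-3\beta^2)$ and for a similar series with $c_1=-1$, reaching $\mathcal M(0,5)$ and $\mathcal M(-1,6)$. The journal version of their paper treats $c_2=k\gamma^2-(k+1)\beta^2$ and its odd analogue, for suitable $k,\beta,\gamma$. These series omit, for instance, $\mathcal M(0,6)$ and $\mathcal M(0,10)$.

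Here we settle the question for all Chern classes (Main Theorem I). For a suitable class of curves, the obstruction space of the bundle given by Serre's construction is additive under disjoint union. Adding lines or double lines therefore carries the two smallest examples of [AO] to every larger $c_2$. Disjoint unions were used to construct bundles in [H1] and [HR]. The spaces with $c_2\le4$ have been described in [H1], [HS], [ES], [LP], [Ch], [BM]. We claim no novelty for their smoothness, but we prove it, apart from the instanton case.

We then ask which singularities occur. Kleppe [K] and Lavrov [L] obtained non-reduced components in moduli of rank-2 sheaves that are not locally free. We show that stable rank-2 bundles already have every singularity that any sheaf on $\mathbb P^3$ has (Main Theorem II). The main tool is the reduction of a symplectic bundle by a section. It was used in [AJTT] and [TTV], for unobstructed bundles of rank 4, to construct generically smooth components.

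## § 1

Put $S=\mathbb C[x,y,z,w]$, $\mathcal O=\mathcal O_{\mathbb P^3}$ and $c_1=-\varepsilon$, with $\varepsilon\in\{0,1\}$. The space $\mathcal M(-\varepsilon,n)$ is non-empty exactly when $n\ge1$ and $\varepsilon n$ is even [H1]. Only such $n$ are considered.

A rank-2 bundle $E$ with $c_1=-\varepsilon$ is stable if and only if $H^0E=0$. Its bundle of traceless endomorphisms is $\operatorname{ad}E=(S^2E)(\varepsilon)$. If $E$ is stable, the tangent space at $[E]$ is $H^1(\operatorname{ad}E)$, obstructions lie in $H^2(\operatorname{ad}E)$, and $h^1(\operatorname{ad}E)-h^2(\operatorname{ad}E)$ depends only on the Chern classes. An *instanton* is a stable $E$ with $c_1=0$ and $H^1E(-2)=0$.

We use three known facts about a stable $E$. Let $M=H^1_*E$.

**(a)** ([BH]; see also [Co, §1].) $E$ is the cohomology of a monad of sums of line bundles
$$0\to A\xrightarrow{\alpha}B\xrightarrow{\beta}C\to0,\tag{1.1}$$
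and $M=\operatorname{coker}H^0_*\beta$. The monad can be taken minimal, that is, without non-zero constant entries. It can also be taken self-dual: $A=C^\vee(-\varepsilon)$, $B$ has a symplectic form with values in $\mathcal O(-\varepsilon)$, and $\beta$ is the adjoint of $\alpha$.

**(b)** (The spectrum, [H2, §7].) There are integers $k_1,\dots,k_{c_2}$, with no gaps and symmetric under $k\mapsto-k-\varepsilon$, such that $h^1E(l)=\sum_i h^0\mathcal O_{\mathbb P^1}(k_i+l+1)$ for $l\le-1$.

**(c)** ([LP].) An instanton with $c_2\le4$ has $H^2(\operatorname{ad}E)=0$.

**Lemma 1.** *A monad (1.1) gives an exact sequence, functorial in the monad,*
$$K\xrightarrow{\ \partial\ }(\textstyle\bigwedge^2M)_\varepsilon\to H^2(\operatorname{ad}E)\to N\to0.$$
*Here $K$ and $N$ are the homology groups at the first and second terms of*
$$H^3(\textstyle\bigwedge^2A)(\varepsilon)\to H^3(A\otimes B)(\varepsilon)\to H^3(S^2B\oplus A\otimes C)(\varepsilon).$$
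*If $C=\mathcal O(a_1)\oplus\mathcal O(a_2)$, then $(\bigwedge^2M)_\varepsilon=(S/J)_{a_1+a_2+\varepsilon}$, where $J$ is generated by the entries of $\beta$.*

*Proof.* As in [LP], consider the symmetric square of the monad:
$$\textstyle\bigwedge^2A\to A\otimes B\to S^2B\oplus A\otimes C\to B\otimes C\to\bigwedge^2C.$$
It lies in degrees $-2,\dots,2$, and its only cohomology is $S^2E$, in degree $0$. Twist it by $\mathcal O(\varepsilon)$. The hypercohomology spectral sequence has only the rows $0$ and $3$, with $E_2^{-2,3}=K$, $E_2^{-1,3}=N$ and $E_2^{2,0}=(\bigwedge^2M)_\varepsilon$. The only differential left is $\partial=d_4$. For the last assertion, $\bigwedge^2M$ is generated by the wedge of the two generators of $M$, and its relations are the entries of $\beta$. ∎

Now let $E$ be stable with $c_2\le4$, and not an instanton. By (b), $M_l=0$ for $l\le-3$, and $(p,q)=(\dim M_{-2},\dim M_{-1})$ is one of
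$$(1,3),\ (1,4)\quad\text{if }\varepsilon=0;\qquad(0,1),\ (0,2),\ (1,3)\quad\text{if }\varepsilon=1.$$

**Lemma 2.** *For such an $E$, take (1.1) minimal and self-dual. There are integers $0\le u\le p$ and $v\ge0$, with $v=0$ if $\varepsilon=0$, such that*
$$C=\mathcal O(2)^p\oplus\mathcal O(1)^{q-4p+u}\oplus\mathcal O^v.$$
*All summands of $B$ have degree at most $1$, and exactly $u$ have degree $1$.*

*Proof.* Let $u$ be the dimension of the kernel of $S_1\otimes M_{-2}\to M_{-1}$. By the Grauert–Mülich theorem, a general linear form is injective on $M_{-2}$. Hence $u\le3p$. The summands of $C$ correspond to minimal generators of $M$, so those of positive degree are as stated.

Let $k\ge0$ be the least integer such that $A$ has no summand of degree $>k$. By stability, $H^0B(l)\to H^0C(l)$ is injective for $l\le-k-1$. By minimality, a summand of $B$ of degree $\ge2$ maps to zero in $C$. So $B$ has no summand of degree $\ge\max(2,k+1)$. If $k=0$, then $H^0B(-1)$ is the kernel of $H^0C(-1)\to M_{-1}$, which has dimension $u$.

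In all cases, then, $B$ has at most three summands of degree $>k$. A summand $\mathcal O(k)$ of $A$ would map to $B$ by at most three non-constant forms. These have a common zero, which is impossible. Hence $k=0$ and all summands of $A$ have negative degree. This gives the shapes of $C=A^\vee(-\varepsilon)$ and of $B$.

It also shows that $H^0B\to H^0C$ is injective. The summand $\mathcal O(1)^u$ maps into $\mathcal O(2)^p$ by linear forms. If $u\ge2$, a Koszul relation between two of them contradicts this injectivity. So $u\le p$. ∎

**Proposition 3.** *$\mathcal M(c_1,c_2)$ is smooth for $c_2\le4$. Moreover $H^2(\operatorname{ad}E)=0$ for all $[E]\in\mathcal M(-1,2)$.*

*Proof.* By (c) we may assume that Lemma 2 applies.

*Case $\varepsilon=0$.* The summands of $A\otimes B$ have degree $\ge-3$, so $N=0$. If $C$ has rank one, then $\bigwedge^2M=0$. Otherwise $C=\mathcal O(2)\oplus\mathcal O(1)$ and $B=\mathcal O(1)\oplus\mathcal O^4\oplus\mathcal O(-1)$. The surjection $B\to\mathcal O(1)$ is then given by four linear forms and a quadric without common zeros. These generate $S_2$, so $(S/J)_3=0$. In both cases Lemma 1 gives $H^2(\operatorname{ad}E)=0$.

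*Case $\varepsilon=1$, $p=0$.* This includes $c_2=2$. The monad is
$$\mathcal O(-2)^q\oplus\mathcal O(-1)^v\to\mathcal O^m\oplus\mathcal O(-1)^m\to\mathcal O(1)^q\oplus\mathcal O^v,\qquad m=q+v+1.$$
Again $N=0$ for degree reasons, and we show that $(\bigwedge^2M)_1=0$.

By minimality, $\mathcal O(-1)^v$ is a subbundle of $\mathcal O^m$. If $v>0$ this forces $m\ge v+3$, since otherwise the matrix drops rank somewhere on $\mathbb P^3$. So if $q=1$, then $v=0$ and $\bigwedge^2M=0$.

Let $q=2$, and let $P:\mathcal O^m\to\mathcal O(1)^2$ be the corresponding block of $\beta$. Its columns are linearly independent over $\mathbb C$, because $H^0B\to H^0C$ is injective. Its rows are sections of $(\ker\varphi)(1)$, where $\varphi:\mathcal O^{v+3}\to\mathcal O(1)^v$ is the transpose of the above inclusion.

- If $v\ge2$, the Buchsbaum–Rim complex resolves $\ker\varphi$ by three terms, which are sums of copies of $\mathcal O(-v)$, $\mathcal O(-v-1)$ and $\mathcal O(-v-2)$. Then $H^0(\ker\varphi)(1)=0$, so $P=0$. This is impossible.

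- If $v=1$, we may take $\varphi=(x,y,z,w)$. The rows of $P$ are then $\varphi\Omega_1$ and $\varphi\Omega_2$, with $\Omega_i$ constant and skew. A common zero of the entries of $P$ would be a common kernel vector of the $\Omega_i$, hence a relation among the columns of $P$. So the entries span $S_1$. Let $e_1,e_2,f$ be the generators of $M$, of degrees $-1,-1,0$. We get $S_1\cdot e_1\wedge e_2=0$. Since $\mathcal O(-1)^4\to\mathcal O$ is onto, also $S_1f\subset Se_1+Se_2$. Hence $(\bigwedge^2M)_1=0$.

- If $v=0$, then $P$ has three independent columns, so $J$ contains two independent linear forms. Since $J$ is generated in degrees $\le2$ and has no zeros, $S/J$ is a quotient of a polynomial ring in two variables by two coprime quadrics. Hence $(S/J)_3=0$.

*Case $\varepsilon=1$, $p=1$.* Here $u=1$, $A=\mathcal O(-3)\oplus\mathcal O(-1)^v$ and $B=\mathcal O(1)\oplus\mathcal O^{v+1}\oplus\mathcal O(-1)^{v+1}\oplus\mathcal O(-2)$. Thus $\mathcal O(-1)^v$ is a subbundle of $\mathcal O(1)\oplus\mathcal O^{v+1}$, which forces $v=0$ as before. So $E$ is one of the generalized null correlation bundles of [E]. The split symplectic bundle $B$ is rigid, so $[E]$ is a smooth point by Lemma 8 below. The proof of that lemma is independent of this section. ∎

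## § 2

Put $c=2-\varepsilon$. Let $Y\subset\mathbb P^3$ be a locally complete intersection curve with $\omega_Y\cong\mathcal O_Y(c-4)$. Serre's construction [H1, §1] gives a bundle $E$ with $c_1=-\varepsilon$ and an exact sequence
$$0\to\mathcal O\to E(1)\to\mathcal I_Y(c)\to0.\tag{2.1}$$
Conversely, every section of $E(1)$ vanishing on a curve gives such a sequence. From it we read off
$$c_2(E)=\deg Y-1+\varepsilon,\qquad H^0E=H^0\mathcal I_Y(c-1),\qquad H^1E(-3)=H^0\mathcal O_Y(c-4).\tag{2.2}$$

Call $Y$ *good* if moreover $H^0\mathcal O_Y(c-4)=0$, and set
$$\delta(Y)=h^1\big((\mathcal O/\mathcal I_Y^2)(c)\big).$$
A disjoint union of good curves is good, and $\delta$ is additive on disjoint unions.

**Lemma 4.** *If the curve $Y$ in (2.1) is good, then $h^2(\operatorname{ad}E)=\delta(Y)$.*

*Proof.* Since $Y$ is a local complete intersection, $S^2\mathcal I_Y=\mathcal I_Y^2$. The symmetric square of (2.1), twisted by $\mathcal O(-c)$, is therefore
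$$0\to E^\vee(-1)\to\operatorname{ad}E\to\mathcal I_Y^2(c)\to0.$$
The groups $H^2E^\vee(-1)$ and $H^3E^\vee(-1)$ are dual to $H^1E(-3)$ and $H^0E(-3)$, and both vanish. Hence
$$H^2(\operatorname{ad}E)\cong H^2\mathcal I_Y^2(c)\cong H^1\big((\mathcal O/\mathcal I_Y^2)(c)\big).\qquad∎$$

For each $\varepsilon$ there is a good curve of degree $1+\varepsilon$ with $\delta=0$.

For $\varepsilon=0$ take a line. Its bundle is $\mathcal O^2$, so $\delta=0$.

For $\varepsilon=1$ take the double line $D$ with ideal $(x^2,xy,y^2,xz^2-yw^2)$. If $L$ is its support, then $\mathcal I_L/\mathcal I_D=\mathcal O_L(1)$ and $\omega_D=\mathcal O_D(-3)$ (see [HS]). So $D$ is good. By (2.2) its bundle lies in $\mathcal M(-1,2)$. Then $\delta(D)=0$ by Proposition 3 and Lemma 4.

Next we need a family in which $\delta$ jumps. For $t\in\mathbb C$ and $d=3+\varepsilon$, put
$$P_t=\begin{pmatrix}x+tz&y&0\\0&x&y\end{pmatrix},\qquad Q=\begin{pmatrix}z^d&0&w^d\\0&w^d&z^d\end{pmatrix}.$$
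The matrix $P_tQ^T$ is symmetric. The $2\times2$ minors of $(P_t\ \ Q)$ include, up to sign, $y^2$, $z^{2d}$, $w^{2d}$ and $x(x+tz)$, and these have no common zero. So $\beta=(P_t\ \ Q)$ and $\alpha=(Q\ \ {-P_t})^T$ define a monad
$$0\to\mathcal O(-2-\varepsilon)^2\xrightarrow{\alpha}\mathcal O(1)^3\oplus\mathcal O(-1-\varepsilon)^3\xrightarrow{\beta}\mathcal O(2)^2\to0.\tag{2.3}$$
Its cohomology $E_t$ has $c_1=-\varepsilon$ and $c_2=5+\varepsilon$. The bundle $E_0$ is one of the examples of [AO]. We verify its properties directly.

**Lemma 5.**

*(i) Each $E_t$ is stable, and $E_t(1)$ has a section, depending algebraically on $t$, whose zero scheme $Y_t$ is a good curve.*

*(ii) $\delta(Y_0)>\delta(Y_t)$ for all $t\ne0$.*

*Proof.* (i) The signed minors of $P_t$ form the vector
$$\sigma_t=\big(y^2,\ -y(x+tz),\ x(x+tz)\big)^T.$$
Its entries have no common factor, so it generates the syzygies of $P_t$. Thus $P_t$ has no linear syzygy, and $H^0E_t=0$.

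The vector $(\sigma_t,0)$ gives a non-zero section of $E_t(1)$. It vanishes on no surface, since $H^0E_t=0$. It does vanish somewhere, since $c_2(E_t(1))=6$. Finally $H^1E_t(-3)=0$ by (2.3), so $Y_t$ is good by (2.2).

(ii) By Lemma 4 we must compare the numbers $h^2(\operatorname{ad}E_t)$. We use Lemma 1. For $t\ne0$ we have $J=(x,y,z,w^d)$, so $(S/J)_{4+\varepsilon}=0$ and $h^2(\operatorname{ad}E_t)=\dim N$.

Let $\varepsilon=1$. Then $N$ is the cokernel of the map $H^3\mathcal O(-5)\to H^3\mathcal O(-4)^6$ given, up to signs, by the six entries of $P_t$. The rank of this map is the dimension of the span of those entries. Hence $h^2(\operatorname{ad}E_t)=3$ for $t\neq0$, while $h^2(\operatorname{ad}E_0)\ge4$.

Let $\varepsilon=0$. Then $N=0$ for all $t$, so $h^2(\operatorname{ad}E_t)=0$ for $t\ne0$. For $t=0$, the group $H^2(\operatorname{ad}E_0)$ is the cokernel of
$$\partial:\ H^3\mathcal O(-4)=\mathbb C\cdot(xyzw)^{-1}\longrightarrow\big(S/(x,y,z^3,w^3)\big)_4=\mathbb C\cdot z^2w^2.$$

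We show by a symmetry that $\partial=0$. Let $\xi$ be a primitive ninth root of unity and $\zeta=\xi^3$. Let $g$ be the substitution $(x,y,z,w)\mapsto(x,\zeta y,z,\xi w)$. With $U=\operatorname{diag}(1,\zeta^{-1})$ and $V=\operatorname{diag}(1,\zeta,\zeta^2)$, one has
$$g(P_0)=UP_0V,\qquad g(Q)=UQV^{-1}.$$
So the matrices $U$ on $A$, $\operatorname{diag}(V,V^{-1})$ on $B$ and $U^{-1}$ on $C$ identify the pull-back of the monad by $g$ with the monad itself. The resulting automorphism commutes with $\partial$. It multiplies the source of $\partial$ by $(\zeta\xi)^{-1}\det U=\xi^2$, and the target by $\xi^2\det U^{-1}=\xi^5$. These eigenvalues differ, so $\partial=0$ and $h^2(\operatorname{ad}E_0)=1$. ∎

**Main Theorem I.** *A non-empty space $\mathcal M(c_1,c_2)$, with $c_1\in\{0,-1\}$, is singular if and only if $c_2\ge5$.*

*Proof.* By Proposition 3, it remains to treat $n=c_2\ge5+\varepsilon$. Choose a curve $Z$ of degree $n-5-\varepsilon$, possibly empty, disjoint from $Y_0$. For $\varepsilon=0$ take a disjoint union of lines, and for $\varepsilon=1$ a disjoint union of projective transforms of $D$. Let $T\subset\mathbb A^1$ be an open neighbourhood of $0$ such that $Y_t\cap Z=\emptyset$ for $t\in T$.

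The curves $Y_t$ form a flat family $\mathcal Y\subset\mathbb P^3\times T$. Put $\mathcal W=\mathcal Y\sqcup(Z\times T)$. The groups $H^1$ and $H^2$ of $\mathcal O(-c)$ on $\mathbb P^3\times T$ vanish, so
$$\operatorname{Ext}^1(\mathcal I_{\mathcal W}(c),\mathcal O)=H^0\mathcal Ext^1(\mathcal I_{\mathcal W}(c),\mathcal O)\cong H^0\mathcal O_{\mathcal Y}\oplus H^0\mathcal O_{Z\times T}.$$
We trivialize the first summand by the extension class of the family $E_t$. For $\lambda\in\mathbb C$, the classes $(1,\lambda)$ give a flat family of torsion-free sheaves
$$0\to\mathcal O\to E_{t,\lambda}(1)\to\mathcal I_{Y_t\sqcup Z}(c)\to0.\tag{2.4}$$

For $\lambda\ne0$ the class generates $\mathcal Ext^1$, so $E_{t,\lambda}$ is locally free. By (2.2) it has $c_2=n$. It is stable, because $H^0\mathcal I_{Y_t\sqcup Z}(c-1)\subset H^0\mathcal I_{Y_t}(c-1)=0$. Lemma 4 gives
$$h^2(\operatorname{ad}E_{t,1})=\delta(Y_t)+\delta(Z)=\delta(Y_t).$$
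By Lemma 5, the tangent space of $\mathcal M(-\varepsilon,n)$ is therefore larger at $[E_{0,1}]$ than at $[E_{t,1}]$ for any $t\ne0$. The dimension of the tangent space is constant near a smooth point. Hence $[E_{0,1}]$ is a singular point. ∎

The open set of instantons in $\mathcal M(0,n)$ is smooth [JV]. The singular points just constructed lie on its boundary.

**Proposition 6.** *For every $n\ge5$, the singular point $[E_{0,1}]$ of $\mathcal M(0,n)$ is a limit of instantons.*

*Proof.* Rao [Ra] proved that stable bundles with a monad of the shape (2.3), with $\varepsilon=0$, are limits of instantons. This settles $n=5$. For $n>5$ we use elementary transformations along lines, in the manner of [JMT]. It suffices to show that $E_{t,1}$ is a limit of instantons for each $t\ne0$ in $T$.

Put $E=E_t$, $R=\mathcal O_Z(1)$ and $G=E_{t,0}$. By (2.4), $G$ is the kernel of the surjection $E\to\mathcal I_{Y_t}(1)\to R$. So $G$ is a stable sheaf. We have $\operatorname{Ext}^2(E,E)=0$ and an exact sequence
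$$0\to\mathcal O_Z(-1)\to E|_Z\to\mathcal O_Z(1)\to0.$$
The latter gives $\operatorname{Ext}^1(E,R)=\operatorname{Ext}^2(E,R)=\operatorname{Ext}^3(R,E)=0$.

It follows that $\operatorname{Ext}^2(G,E)=0$, that $\operatorname{Ext}^1(G,R)\cong\operatorname{Ext}^2(R,R)$, and that $\operatorname{Ext}^1(G,E)\to\operatorname{Ext}^2(R,E)$ is onto. The map
$$\operatorname{Ext}^2(R,E)=H^0E|_Z(1)\to H^0\mathcal O_Z(2)=\operatorname{Ext}^2(R,R)$$
is onto as well, since $H^1\mathcal O_Z=0$. Hence $\operatorname{Ext}^1(G,E)\to\operatorname{Ext}^1(G,R)$ is onto, and $\operatorname{Ext}^2(G,G)=0$.

So $G$ lies on a unique component $X$ of the moduli space of stable sheaves. This component contains all the $E_{t,\lambda}$, and its general point is therefore locally free.

Now deform $E$ to an instanton. The quotient $E\to R$ deforms with it, because $\operatorname{Ext}^1(E,R)=0$. The kernels $G'$ lie on $X$ and satisfy $H^1G'(-2)=0$. Thus the general point of $X$ is an instanton. ∎

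In particular, the scheme $\mathcal M(0,5)$ is not smooth along the whole closure of the instanton locus, although the wording of [AJTT, Main Theorem 2] may suggest that it is.

It is asked in [AO] whether all the singular points $E_{\beta,\gamma}$ constructed there are limits of instantons. They are not. For $(\beta,\gamma)=(2,4)$ their monad gives $h^1E(-2)=2h^0\mathcal O(2)-3=17$. The parity of this number is a topological invariant [AR], and it is even for instantons.

## § 3

Following [V], we say that two deformation problems have the same *singularity type* if their hulls become isomorphic after adjoining power series variables. This holds whenever there is a smooth morphism from one problem to the other. For a stable bundle $E$, the hull is the completed local ring of $\mathcal M(c_1,c_2)$ at $[E]$.

**Lemma 7.** *For every coherent sheaf $G$ on $\mathbb P^3$ there is a vector bundle $W$ of rank $\ge2$ whose deformations have the same singularity type as those of $G$.*

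*Proof.* Take $m\gg0$, so that $H^1G(m)=H^1G(m-4)=0$. Choose an exact sequence
$$0\to G'\to\mathcal P\to G\to0,\qquad\mathcal P=\mathcal O(-m)^r.$$
A deformation of the quotient $\mathcal P\to G$ gives a deformation of $G$ and one of $G'$. We show that both morphisms of functors are smooth.

The first is smooth because $H^1G(m)=0$, so sections of $G(m)$ lift along any small extension.

For the second, the obstruction to lifting the map $G'\to\mathcal P$ along a small extension lies in
$$\operatorname{Ext}^1(G',\mathcal P)\cong\operatorname{Ext}^2(G,\mathcal P)\cong\big(H^1G(m-4)^\vee\big)^r=0.$$
Any lift is injective with flat cokernel, since it is injective on the closed fibre.

So $G$ and $G'$ have the same singularity type. After three such steps the sheaf is locally free, by the syzygy theorem. Its rank is at least 2 if $r$ is taken large in the last step. ∎

By a *symplectic bundle* we mean a bundle $F$ with a non-degenerate alternating form with values in $\mathcal O(-\varepsilon)$. Its deformations, which always include the form, are governed by $\mathfrak{sp}(F)=(S^2F)(\varepsilon)$: the tangent space is $H^1$ and obstructions lie in $H^2$.

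We use the standard smoothness criterion [FM]: a morphism of deformation problems is smooth if it is surjective on tangent spaces and injective on compatible obstruction spaces. In rank 2 we have $\mathfrak{sp}(F)=\operatorname{ad}F$, so forgetting the form does not change the singularity type.

**Lemma 8.** *Let $F$ be a symplectic bundle and $s:\mathcal O(-a)\to F$ a nowhere vanishing map. Assume $H^1F(a)=H^1F(a-4)=0$. Then the symplectic bundles $F$ and $F'=s^\perp/s$ have the same singularity type.*

*Proof.* The symplectic group is transitive on non-zero vectors. Hence deformations of the pair $(F,s)$ are locally trivial, and they are governed by the annihilator of $s$ in $\mathfrak{sp}(F)$. This annihilator is $\mathfrak h=(S^2s^\perp)(\varepsilon)$. The morphisms $(F,s)\mapsto F$ and $(F,s)\mapsto F'$ correspond to the exact sequences
$$0\to\mathfrak h\to\mathfrak{sp}(F)\to F(a)\to0,$$
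$$0\to s^\perp(\varepsilon-a)\to\mathfrak h\to\mathfrak{sp}(F')\to0.$$

The first morphism is smooth by the criterion, since $H^1F(a)=0$. The second is smooth provided $H^2s^\perp(\varepsilon-a)=0$. The sequence
$$0\to s^\perp(\varepsilon-a)\to F(\varepsilon-a)\to\mathcal O\to0$$
embeds this group in $H^2F(\varepsilon-a)$. Since $F^\vee=F(\varepsilon)$, the latter is dual to $H^1F(a-4)=0$. ∎

For $a>0$, the definition of $F'$ also gives
$$H^0F'=\ker\big(\langle s,\cdot\rangle:H^0F\to H^0\mathcal O(a-\varepsilon)\big).\tag{3.1}$$

**Main Theorem II.** *Let $G$ be a coherent sheaf on $\mathbb P^3$. There is an integer $n_0$ such that, for $c_1\in\{0,-1\}$ and every $c_2\ge n_0$ with $c_1c_2$ even, the scheme $\mathcal M(c_1,c_2)$ has a point with the singularity type of the deformation space of $G$.*

*Proof.* Fix $\varepsilon$.

*Step 1: a symplectic bundle.* Take $W$ as in Lemma 7. Put $F=W(m)\oplus W^\vee(-m-\varepsilon)$, with its natural symplectic form. Then
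$$\mathfrak{sp}(F)=\operatorname{End}W\oplus(S^2W)(2m+\varepsilon)\oplus(S^2W^\vee)(-2m-\varepsilon).$$
For $m\gg0$ the last two summands have $H^1=0$. By the criterion, $W\mapsto F$ is smooth.

*Step 2: a stable bundle of rank 2.* Let $F$ be symplectic of rank $\ge4$. For $a\gg0$, the vanishing hypotheses of Lemma 8 hold and $F(a)$ is globally generated. A general $s\in H^0F(a)$ then vanishes nowhere, since the rank exceeds 3.

We claim that also $H^0F'=0$ for general $s$. Choose finitely many distinct points, and a linear form on the fibre of $F$ at each, so that no non-zero section of $F$ is killed by all these forms. For $a\gg0$ there is an $s$ such that $\langle s,\cdot\rangle$ takes the chosen values at these points. The map in (3.1) is injective for this $s$, hence for general $s$. This proves the claim.

Replacing $F$ by $F'$ lowers the rank by 2 and preserves the singularity type. Repeating this, we reach a rank-2 bundle $E$ with $c_1=-\varepsilon$ and $H^0E=0$ which has the singularity type of $G$.

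*Step 3: all large $c_2$.* Put $F=E\oplus\mathcal O(b)\oplus\mathcal O(-b-\varepsilon)$. Then $\mathfrak{sp}(F)$ is the direct sum of $\operatorname{ad}E$, $E(b+\varepsilon)$, $E(-b)$ and line bundles. So $E\mapsto F$ is smooth for every sufficiently large $b$.

Take $a=b+1+\varepsilon$. For every sufficiently large $b$, the bundle $F(a)$ is globally generated and $H^1F(a)=H^1F(a-4)=0$. Let $s\in H^0F(a)$ be general. By Lemma 8, the rank-2 bundle $E'=s^\perp/s$ has the singularity type of $E$.

The last component of $s$ is a non-zero linear form. The map (3.1) is, up to sign, multiplication by this form on $H^0F=H^0\mathcal O(b)$. It is therefore injective, and $E'$ is stable. Finally $c_1(E')=-\varepsilon$ and
$$c_2(E')=c_2(E)-b(b+\varepsilon)+a(a-\varepsilon)=c_2(E)+2b+1+\varepsilon.$$
For $\varepsilon=1$ this gives all large even integers. For $\varepsilon=0$ it gives all large integers of one parity. Applying Step 3 again to one of the bundles $E'$ gives the other parity. ∎

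Let $X\subset\mathbb P^3$ be a closed subscheme of codimension $\ge2$. Then the deformations of the sheaf $\mathcal I_X$ are those of the subscheme $X$. Indeed, a flat deformation of $\mathcal I_X$ is invertible off $X$ and has trivial determinant. The resulting map to $\mathcal O$ extends across $X$, and it is injective with flat cokernel. So Main Theorem II applies to every singularity of a Hilbert scheme of curves or points in $\mathbb P^3$.

**Corollary.** *Fix $k\ge1$. All but finitely many of the non-empty spaces $\mathcal M(c_1,c_2)$ have an irreducible component of multiplicity at least $2^k$. In particular, only finitely many of them are reduced.*

*Proof.* Mumford [Mu] found a generically non-reduced component of the Hilbert scheme of smooth space curves of degree 14 and genus 24. Let $X$ be a disjoint union of $k$ general curves from this component. Near $[X]$ the Hilbert scheme is, étale locally, the product of the $k$ corresponding germs. Its completed local ring therefore has length at least $2^k$ at a minimal prime.

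For local rings of schemes of finite type over $\mathbb C$, lengths at minimal primes are unchanged by completion and by adjoining variables. Now apply Main Theorem II to $G=\mathcal I_X$. ∎

Main Theorem II also shows that Murphy's law in the sense of [V], over $\mathbb C$ and with the full scheme structure, holds for stable rank-2 bundles on $\mathbb P^3$ if and only if it holds for arbitrary coherent sheaves on $\mathbb P^3$. We do not decide whether it does.

## REFERENCES

[AJTT] C. Almeida, M. Jardim, A. Tikhomirov, S. Tikhomirov. New moduli components of rank 2 bundles on projective space. arXiv:1702.06520.

[AO] V. Ancona, G. Ottaviani. On singularities of $\mathcal M_{\mathbb P^3}(c_1,c_2)$. alg-geom/9502008; expanded version in *Internat. J. Math.* **9** (1998).

[AR] M. F. Atiyah, E. Rees. Vector bundles on projective 3-space. *Invent. Math.* **35** (1976).

[BH] W. Barth, K. Hulek. Monads and moduli of vector bundles. *Manuscripta Math.* **25** (1978).

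[BM] C. Bănică, N. Manolache. Rank 2 stable vector bundles on $\mathbb P^3(\mathbb C)$ with Chern classes $c_1=-1$, $c_2=4$. *Math. Z.* **190** (1985).

[Ch] M.-C. Chang. Stable rank 2 bundles on $\mathbb P^3$ with $c_1=0$, $c_2=4$ and $\alpha=1$. *Math. Z.* **184** (1983).

[Co] I. Coandă. On the spectrum of a stable rank 2 vector bundle on $\mathbb P^3$. arXiv:2401.10783.

[E] L. Ein. Generalized null correlation bundles. *Nagoya Math. J.* **111** (1988).

[ES] G. Ellingsrud, S. A. Strømme. Stable rank-2 vector bundles on $\mathbb P^3$ with $c_1=0$ and $c_2=3$. *Math. Ann.* **255** (1981).

[FM] B. Fantechi, M. Manetti. Obstruction calculus for functors of Artin rings, I. *J. Algebra* **202** (1998).

[H1] R. Hartshorne. Stable vector bundles of rank 2 on $\mathbb P^3$. *Math. Ann.* **238** (1978).

[H2] R. Hartshorne. Stable reflexive sheaves. *Math. Ann.* **254** (1980).

[HR] R. Hartshorne, A. P. Rao. Spectra and monads of stable bundles. *J. Math. Kyoto Univ.* **31** (1991).

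[HS] R. Hartshorne, I. Sols. Stable rank 2 vector bundles on $\mathbb P^3$ with $c_1=-1$, $c_2=2$. *J. reine angew. Math.* **325** (1981).

[JMT] M. Jardim, D. Markushevich, A. Tikhomirov. New divisors in the boundary of the instanton moduli space. *Moscow Math. J.* **18** (2018).

[JV] M. Jardim, M. Verbitsky. Trihyperkähler reduction and instanton bundles on $\mathbb{CP}^3$. *Compos. Math.* **150** (2014).

[K] J. O. Kleppe. Moduli spaces of reflexive sheaves of rank 2. *Canad. J. Math.* **62** (2010).

[L] A. Lavrov. A new non-reduced moduli component of rank 2 semistable sheaves on $\mathbb P^3$. arXiv:2012.05611.

[LP] J. Le Potier. Sur l'espace des modules des fibrés de Yang et Mills. In *Mathématique et Physique, Sém. École Norm. Sup. 1979–1982*, Birkhäuser (1983).

[M] M. Maggesi. $\mathcal M_{\mathbb P^3}(0,2d^2)$ is singular. *Forum Math.* **8** (1996).

[MR] R. M. Miró-Roig. Singular moduli spaces of stable vector bundles on $\mathbb P^3$. *Pacific J. Math.* **172** (1996).

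[Mu] D. Mumford. Further pathologies in algebraic geometry. *Amer. J. Math.* **84** (1962).

[Ra] A. P. Rao. A family of vector bundles on $\mathbb P^3$. In *Lecture Notes in Math.* **1266**, Springer (1987).

[TTV] A. Tikhomirov, S. Tikhomirov, D. Vasiliev. Construction of stable rank 2 vector bundles on $\mathbb P^3$ via symplectic bundles. arXiv:1804.07984.

[V] R. Vakil. Murphy's law in algebraic geometry: badly-behaved deformation spaces. *Invent. Math.* **164** (2006).
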